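# n-Fold Integer Programming with a Near-Linear Exponent in the Number of Linking Constraints

Claude

*Autonomous unpublished manuscript*

**Abstract.** The known fixed-parameter algorithms for n-fold integer programming have an exponent quadratic in the number r of linking constraints. We show that this is unnecessary for feasibility. When the coefficients and the number of local constraints are bounded, a solution can be found deterministically in time 2^{O(r log⁵ r)}·poly(input). The exponent is optimal up to polylogarithmic factors unless FPT = W[1]. As consequences, the ILP Hypothesis of Rohwedder and Węgrzycki is false, and Closest String on k strings over any alphabet is solvable in time 2^{O(k log⁵ k)}·poly(input).

## 1. Introduction

An *n-fold integer program* asks for x₁,…,xₙ ∈ ℤ^t_{≥0} with

$$\sum_i A_ix_i=b_0,\qquad B_ix_i=b_i\quad(i=1,\dots,n).\tag{1}$$

Each Aᵢ has r *linking* rows, each Bᵢ has s *local* rows, and all entries are integers of absolute value at most Δ. The program is *combinatorial* if every Bᵢ is the single row (1,…,1). Right-hand sides are written in binary. Logarithms are to base 2, and "poly" denotes a polynomial in the input length whose degree is an absolute constant.

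### Previous results

- **General n-fold programs.** Eisenbrand, Hunkenschröder and Klein [1] and Koutecký, Levin and Onn [2] obtained exponents of order r²s + rs². Cslovjecsek et al. [3] obtained 2^{O(rs²)}(rsΔ)^{O(r²s+s²)}·poly.
- **Combinatorial n-fold programs.** These were introduced by Knop, Koutecký and Mnich [4]. The best fixed-parameter bound is (rΔ)^{O(r²)}·poly. Recent algorithms [5, 6, 7], the latest from November 2026, have a linear exponent but put n in the base, giving (nrΔ)^{O(r)}.
- **Programs with r equations and bounded variables.** This is the special case of two columns per block. Eisenbrand and Weismantel [8] gave (rΔ)^{O(r²)}·poly. For *fixed r*, Chen, Mao and Zhang recently obtained dependence Δ^{r+ε} for feasibility [9] and Δ^{2r+ε} for optimization [10]. Jin and Mao [11] independently treated feasibility for r = 1. These bounds leave the dependence on r unspecified. The *ILP Hypothesis* [12] asserts that no 2^{O(r^{2−ε})}·poly algorithm exists for Δ = O(1).

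Thus it was open whether n-fold programming needs an exponent quadratic in r, even for s = Δ = 1.

### New results

**Theorem 1.** Suppose the entries of linking row j have absolute value at most the positive integer Δⱼ, and let Φ = Σⱼ log(4rΔⱼ). A combinatorial n-fold program can be solved, or found infeasible, deterministically in time 2^{O(Φ log⁴Φ)}·poly.

**Theorem 2.**

(a) The same bound holds for every program (1), with Φ = r log(4r) + r(2sΔ)^{O(s)}. For fixed s and Δ it is **2^{O(r log⁵ r)}·poly**.

(b) If (1) has additional bounds lᵢ ≤ xᵢ ≤ uᵢ with ‖uᵢ−lᵢ‖₁ ≤ U, it can be solved in time 2^{O(Φ log⁴Φ)}(2UΔ)^{O(s)}·poly, where Φ = r log(4rUΔ).

For Δ = O(1) and U = (2s)^{O(s)}, part (b) gives exponent Õ(rs+s²) instead of a cubic one.

**Corollary 3.**

(a) Feasibility of Ax = b, l ≤ x ≤ u over the integers, with r equations, is decidable in time 2^{O(Φ log⁴Φ)}·poly, where Φ = r log(4rΔ). Hence the ILP Hypothesis is false. The Strong ILP Hypothesis, which underlies the cubic lower bound for n-fold programs in [12], fails for every value of its parameter δ.

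(b) Closest String with k strings is solvable in time 2^{O(k log⁵ k)}·poly, for any alphabet, with wildcards and individual radii allowed. The previous bound was k^{O(k²)}·poly [4].

The results are unconditional. Unless FPT = W[1], even 0/1 systems with r equations admit no 2^{o(r)}·poly algorithm, with effective little-o [13]. So the dependence on r is settled up to polylogarithmic factors in the exponent.

**Scope.** These are feasibility results. An objective with coefficients at most C can be added as a row in Theorem 1, which adds O(log(2rC)) to Φ. We do not obtain the same bound for arbitrarily large costs. The dependence on s in Theorem 2(a) is worse than in [3]. For fixed r and growing Δ, [9] is faster than Corollary 3(a).

### Ideas and credit

Soheil, Simonov and Friedrich [14] treat string positions as independent blocks coupled by a few rows. Following [15], they use *carry variables* to trade large coefficients for extra rows. They use this trade in a hardness reduction. Our algorithm adds rows that resemble carries, choosing each adaptively so that one new row halves a normalized volume of the coefficients.

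Several ingredients also appear in the fixed-dimension algorithms [9, 10, 11]: an interior/boundary dichotomy, a reserve that repairs rounding errors, thin additional coordinates, and volume potentials. Two obstacles remain in our setting.

First, there are about Φ rounds, so we cannot lose a factor 2^{dimension} per round. We avoid this with a dimension-free packing bound for caps (Lemma 9), together with a choice of scale that charges every guess to the progress it makes.

Second, when blocks have many options, we cannot identify the blocks in which a solution makes an exceptional choice. We leave these blocks unidentified until a final dynamic program.

The use of dissociated sets follows Chang's covering argument. Translating caps along their normals goes back to Dudley and to Bronshtein and Ivanov.

## 2. The core problem and four tools

**Selection.** Given nonempty sets O₁,…,Oₙ ⊆ ℤ^r ∩ ∏ⱼ[−Δⱼ,Δⱼ] and a vector b, choose an *option* xᵢ ∈ Oᵢ in every *block* i so that Σxᵢ = b.

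Sections 2–4 solve Selection within the time of Theorem 1. Increase Φ to a power of two exceeding a sufficiently large absolute constant. Note that r ≤ Φ. Put

$$N=2\Phi\log\Phi,\quad M=\Phi^8,\quad G=\Phi^{14},\quad \ell=2\log\Phi,$$
$$T=G^{\ell+2},\quad L=\Phi^3T,\quad W=\Phi^8T,\quad H=\Phi^5W.$$

Then N ≤ Φ² and log H = O(log²Φ).

Let 𝓜 be a finite symmetric set of integer vectors containing 0. Write K for its convex hull, Λ for the lattice it generates, and D for the rank of Λ. Its *normalized volume* is ν = D!·vol(K)/det Λ, with ν = 1 if D = 0.

A sequence of vectors is *dissociated* if its subset sums are distinct. If appending d destroys this property, then d is a {−1,0,1}-combination of the sequence.

**Lemma 4.**

(a) Let 𝓜′ ⊆ 𝓜 be another such set. Then ν′ ≤ ν. If Λ′ ≠ Λ or K ⊄ 2DK′, then ν′ ≤ ν/2.

(b) Suppose ν ≤ 2^Φ. Then D ≤ Φ, and any D independent elements of 𝓜 generate a sublattice of index at most 2^Φ. In polynomial time we can choose them so that all elements of 𝓜 have coordinates in [−2,2]. Every dissociated sequence from 𝓜 has length at most N.

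*Proof.* (a) Adding a pair ±d outside the current span doubles the normalized volume. Within the same span, adding vectors cannot decrease the volume, and it divides the determinant by an integer.

It remains to treat Λ′ = Λ and K ⊄ 2DK′. Some unit functional has maximum h on K′ and maximum above 2Dh on K. Let a be the volume of the central section of K′ orthogonal to it. By symmetry and Brunn's theorem, vol K′ ≤ 2ha. A double cone over this section gives vol K ≥ 4ha.

(b) If D independent elements generate a sublattice of index ι, their cross-polytope gives ν ≥ 2^D ι. This proves the first two claims. While some element has a coordinate exceeding 2 in absolute value, exchange it into the basis. The index more than doubles, so there are at most Φ exchanges. (This is the standard barycentric-spanner argument.)

A dissociated sequence of length N would give 2^N points of Λ in [−2N,2N]^D. This box contains at most 2^Φ(4N+1)^Φ < Φ^{2Φ} = 2^N such points. ∎

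**Lemma 5 (flatness, after Lenstra).** Let Γ be a lattice of rank 1 ≤ d ≤ N. Let X be a full-dimensional polytope in its span, given as a linear image of an explicit rational polytope. In time N^{O(N)}·poly we can do one of the following:

- find a nonzero linear functional, integral on Γ, whose width on X is at most N³;
- conclude that every translate of X within the span contains a point of Γ. Such a point can then be found in the same time.

*Proof.* In polynomial time we find concentric inner and outer ellipsoids for X with ratio (d+1)√d [16]. Use the norm in which the inner one is a unit ball. Shortest and closest lattice vectors can be computed in time d^{O(d)}·poly [17].

If the dual lattice has a nonzero vector of length below d, its width on X is at most 2d(d+1)√d ≤ N³. Otherwise Γ has covering radius at most 1, because the covering radius times the shortest dual length is at most d [18]. A closest-vector computation then gives the point. ∎

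A *fractional selection* z is a probability distribution on the options of each block. Given maps Fᵢ on the options, write F(z) = Σᵢ 𝔼Fᵢ(zᵢ). Write F_I(z) for the sum over i ∈ I.

**Lemma 6 (canonical rounding).** Let the Fᵢ take values in ℚ^d, and let K_F be the convex hull of all Fᵢ(a)−Fᵢ(a′). There is a polynomial-time decoder with the following property. For every set I of blocks and every fractional selection z, there is an integral selection y such that F_I(y)−F_I(z) ∈ dK_F and the decoder returns y on input F(y).

The decoder does not know I.

*Proof.* On input p, the decoder minimizes a fixed linear cost over the fractional selections with F-sum p. Give the j-th variable cost R^j, where R−1 bounds the absolute entries of all primitive circuits of the constraint matrix. These costs have polynomial length, and no circuit has cost zero. The difference of two optima would decompose conformally into circuits of cost zero. Hence optima are unique.

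Take an optimal vertex of the analogous program on the blocks I, with right-hand side F_I(z). It has at most |I|+d positive variables, so at most d fractional blocks. By duality, there is λ such that every option in its support minimizes cost(a)−λ·Fᵢ(a) within its block.

Let yᵢ be a support option for i ∈ I, and any such minimizer for i ∉ I. Then F_I(y)−F_I(z) ∈ dK_F. Also y minimizes cost−λ·F over all fractional selections, so it is the unique optimum for right-hand side F(y). ∎

**Lemma 7 (local search).** Given a selection that differs from some solution in at most W blocks, we can find a solution in time W^{O(Φ)}·poly.

*Proof.* Process the blocks in order, recording the change in the partial sum. Coordinate j of this change can be restricted to [−2ΔⱼW, 2ΔⱼW]. This leaves at most (4W)^Φ states per block. ∎

## 3. States and accounting

We describe an algorithm that reads *advice* bits. If the instance has a solution, some advice string of length O(Φ log⁴Φ) makes it find one in time 2^{O(Φ log²Φ)}·poly. We try all advice strings, enforce this time limit, and verify each output. It therefore suffices to fix a solution x and describe the correct advice.

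A *state* consists of:

- nonempty sets Cᵢ ⊆ Oᵢ;
- integer feature vectors vᵢ(a) for a ∈ Cᵢ, whose first r coordinates equal a;
- linear inequalities ψ·p ≤ γ on the feature space.

Selections now use the sets Cᵢ. Let P be the polytope of fractional selections z for which v(z) satisfies the inequalities, and let Q = v(P).

A *move* is a vector vᵢ(a)−vᵢ(a′) with a,a′ ∈ Cᵢ. The set of moves defines K, Λ, D and ν. The feature sums of integral selections lie in one coset of Λ. Let **S be the set of points of this coset in Q**. Write |ψ| for the maximum of ψ on K.

Initially Cᵢ = Oᵢ, vᵢ(a) = a, and the inequalities are |pⱼ−bⱼ| ≤ 2ΔⱼW. By Lemma 4(a), the initial state has

$$\nu\le r!\prod_j4\Delta_j\le2^\Phi,\qquad |S|\le(4W)^\Phi.$$

A round may delete options, add inequalities, or append a feature coordinate. To *freeze* a block is to delete all but one of its options.

For the analysis we maintain a *shadow* selection y. Initially y = x. Whenever yᵢ is deleted, we replace it by any remaining option. Block i is *lost* if xᵢ ∉ Cᵢ, and *active* if |Cᵢ| ≥ 2. The algorithm knows neither the shadow nor the lost blocks.

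Every round will obey three rules.

- **(R1)** At most 2Φ⁵T entries of the shadow change.
- **(R2)** At most T/Φ² blocks become lost and remain active.
- **(R3)** At the end of the round, each new inequality has slack at least W|ψ| at v(y).

The initial inequalities also satisfy (R3). Call a state *good* if it is reached by at most Φ² such rounds and has ν ≤ 2^Φ and log|S| ≤ Φ².

In a good state the shadow has undergone at most 2Φ⁷T ≤ W/2 changes. Thus at most W/2 blocks are lost, and at most T are both lost and active. Changing one entry uses at most |ψ| of the slack of an inequality, and |ψ| never increases. Therefore:

$$\text{Every selection differing from }y\text{ in at most }W/2\text{ blocks lies in }P.\tag{2}$$

In particular S is nonempty.

**Proposition 8.** From a good state, a round with correct advice takes time 2^{O(Φ log²Φ)}·poly. It either finds a solution using O(Φ log³Φ) advice bits, or obeys (R1)–(R3) and has one of two types.

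- **Type A.** It at least halves ν, multiplies |S| by at most W², and reads no advice.
- **Type B.** It does not increase ν, divides |S| by 2^κ for some κ ≥ 1, and reads O(κ log²Φ) bits.

This proposition solves Selection. Since ν ≥ 1, there are at most Φ rounds of type A. Since |S| ≥ 1, the values κ sum to at most

$$\Phi\log(4W)+2\Phi\log W=O(\Phi\log^2\Phi).$$

By induction, both the number of rounds and log|S| stay below Φ², so all states are good. The total advice has length O(Φ log⁴Φ).

## 4. One round: proof of Proposition 8

If D = 0, the only selection is the shadow, and Lemma 7 finds a solution. Assume D ≥ 1.

### Step 1: Build a reserve

Construct L *groups* in succession. Each group is a maximal dissociated sequence of moves from distinct blocks that no earlier group uses. The blocks used are *reserve* blocks. They are active, and there are at most LN ≤ Φ⁵T of them. The other blocks, and their moves, are *ordinary*.

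By maximality, every ordinary move is a difference of two subset sums of each group. This gives the following property.

**(∗)** For every group and every ordinary move d, there are two selections on the group's blocks whose feature sums differ by d.

Let K° and Λ° be the hull and the lattice of the ordinary moves together with 0. If Λ° ≠ Λ or K ⊄ 2DK°, freeze the reserve blocks and end the round. By Lemma 4(a), it has type A.

Otherwise choose a basis among the ordinary moves by Lemma 4(b). For the rest of the round use coordinates in this basis, with the origin at the feature sum of some integral selection. Write □ = [−1,1]^D. Then S = Q∩Λ, the lattice ℤ^D has index ι ≤ 2^Φ in Λ, and

$$\{p:\|p\|_1\le1\}\subseteq K^\circ\subseteq2\square,\qquad K\subseteq4D\square.\tag{3}$$

Assign ⌊L/D⌋ ≥ 16DT groups to each basis vector. By (∗), (2) and convexity, **Q contains a translate of 8DT□**. We derive two counting estimates from this.

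The unit cubes centered at the points of Λ cover almost every point exactly ι times. Shrink Q by the factor 1−1/(8DT) about the center of its inscribed cube. Every unit cube meeting the shrunken body has its center in Q, so |S| ≥ (7/8)ι·vol Q. Expanding about the same center gives vol(Q+(T+1)□) ≤ e^{1/4}vol Q. Hence ι·vol(Q+(T+1)□) ≤ 2|S|, and so

$$|(Q+T\square)\cap\Lambda|\le2|S|.\tag{4}$$

A slab of relative width ω contains at most a fraction Dω of the volume of a convex body. Indeed, the body contains the two cones joining any section parallel to the slab to its extreme points on either side. Apply this to Q+½□. For ψ ≠ 0 and any interval J of length h, we obtain

$$|\{p\in S:\psi\cdot p\in J\}|\le \frac{2D(h+\|\psi\|_1)}{\operatorname{width}_\psi Q}\,|S|.\tag{5}$$

### Step 2: Cut a long direction

Suppose some coordinate has width R > Φ³W on Q. Put h = ⌈R/(32D)⌉, so h ≥ 4DW. Using O(log Φ) bits, the advice gives an integer j such that this coordinate of v(y) lies in [jh,(j+1)h].

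Restrict the coordinate to [(j−1)h,(j+2)h] and end the round. Rule (R3) follows from (3). By (5), the fraction of S that remains is at most 2D(3h+1)/R ≤ 1/2. The round has type B.

From now on, **Q has ℓ∞-diameter at most Φ³W**. We can list S by solving 2^{O(Φ log²Φ)} linear programs.

### Step 3: Look for a carry

In every ordinary block fix oᵢ ∈ Cᵢ and put fᵢ(a) = vᵢ(a)−vᵢ(oᵢ). Choose a maximal dissociated sequence g₁,…,g_k among these vectors, so k ≤ N. Define π: ℝ^k → ℝ^D by π(eⱼ) = gⱼ.

Give each ordinary option a *digit vector* uᵢ(a) ∈ {−1,0,1}^k with πuᵢ(a) = fᵢ(a). Choose uᵢ(oᵢ) = 0, and give the option defining gⱼ the digit vector eⱼ. The sums f(z) and u(z) run over ordinary blocks only. We have π(ℤ^k) = Λ and, using (3),

$$K^\circ\subseteq\pi([-2,2]^k),\qquad 3\Phi^3W\square\subseteq HK^\circ.\tag{6}$$

Fix z₀ ∈ P. For every z ∈ P,

$$\|f(z)-f(z_0)\|_\infty\le\Phi^3W+4D\Phi^5T\le2\Phi^3W.\tag{7}$$

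Let Γ = ℤ^k ∩ ker π and

$$X=\ker\pi\cap\left\{\frac{u(z)-u(z_0)}H+e:\ z\in P,\ \|e\|_\infty\le M/2\right\}.$$

If Γ = {0}, go to Step 4. Otherwise apply Lemma 5 to Γ and X. If its second outcome occurs, go to Step 4.

Suppose it returns a functional ψ of width at most N³. We extend ψ to ℝ^k in two ways. Since Γ is a primitive sublattice, ψ extends to some w ∈ ℤ^k. Since X contains ker π ∩ [−M/2,M/2]^k, Hahn–Banach gives a real extension ε with

$$\|\varepsilon\|_1\le N^3/M\le\Phi^{-2}.$$

The difference w−ε vanishes on ker π. Hence, for some θ,

$$w\cdot u_i(a)=\theta\cdot f_i(a)+\varepsilon\cdot u_i(a).\tag{8}$$

The integer on the left is the carry. It is the nearest integer to θ·fᵢ(a). Append it as a new feature coordinate in the ordinary blocks. Freeze the reserve blocks, give them new coordinate 0, and end the round. We check that this round has type A.

*The normalized volume halves.* The new moves generate {(πe, w·e) : e ∈ ℤ^k}. Since w is nonzero and integral on Γ, this lattice has rank D+1 and determinant at least det Λ. By (8), the new hull lies in {(p,c) : p ∈ K, |c−θ·p| ≤ 2Φ⁻²}. Thus ν′ ≤ 4(D+1)Φ⁻²ν ≤ ν/2.

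*The set S grows little.* Let z ∈ P. By (6) and (7), there is e with ‖e‖∞ ≤ 2 and (u(z)−u(z₀))/H + e ∈ X. Also 0 ∈ X. Therefore

$$|\varepsilon\cdot(u(z)-u(z_0))|\le H(N^3+1).$$

Once the reserve is frozen, the old feature sum determines f(z). By (8), each old point of S has at most 2H(N³+1)+1 ≤ W² extensions.

### Step 4: Deep or shallow

We now know that every translate of X in ker π contains a point of Γ.

Let I be the set of ordinary blocks that are not lost. At most T ordinary blocks outside I are active, and inactive blocks have fᵢ = 0 and uᵢ = 0. So every fractional selection z satisfies

$$\|f(z)-f_I(z)\|_\infty\le2T,\qquad\|u(z)-u_I(z)\|_\infty\le T.\tag{9}$$

Put Z = Σ_{i∈I} conv fᵢ(Cᵢ). Call x *deep* if f_I(x)+G□ ⊆ Z, and *shallow* otherwise. One advice bit tells us which case holds.

### Step 5: If x is deep, finish

We show that some solution is close to a selection with a short description.

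**Prepare repairs.** At least L−T ≥ 2Mk groups contain no lost block. Assign 2M of them to each gⱼ. By (∗), each has a lower and an upper setting whose sums differ by gⱼ. Put M of these groups in each setting. By switching settings we can then add πe to the feature sum, for any e ∈ ℤ^k with ‖e‖∞ ≤ M.

Changing x to these central settings changes its feature sum by some δ ∈ Λ, where ‖δ‖∞ ≤ 8MN²D ≤ G. Put β = f_I(x)−δ. Since x is deep, β ∈ Z∩Λ.

**Round once.** By Lemma 6 for f, there is a selection y¹ on the ordinary blocks, decodable from f(y¹), such that

$$f_I(y^1)-\beta\in DK^\circ.$$

Since f_I(x) = f_I(y), equations (7) and (9) show that β and f(y¹) lie within ℓ∞-distance 3Φ³W of f(z₀). Both belong to Λ. The advice supplies β, f(y¹) and u(y¹)−u_I(y¹), using O(N log W) bits. The algorithm computes y¹ and

$$\xi_0=u_I(y^1)+\frac{u(z_0)-u(y^1)}H.$$

**Find integral digits.** By (6), πξ₀−β ∈ (D+1)K°. Linear programming gives e₀ with ‖e₀‖∞ ≤ 2(D+1) and π(ξ₀+e₀) = β.

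The fiber π⁻¹(β) contains an integer point, because β ∈ π(ℤ^k). Hence Lemma 5 finds

$$\xi\in\mathbb Z^k\cap(\xi_0+e_0+X).$$

(If Γ = {0}, take ξ = ξ₀+e₀.) Then πξ = β. Moreover, for some z′ ∈ P and some e with ‖e‖∞ ≤ M/2,

$$\xi=u_I(y^1)+\frac{u(z')-u(y^1)}H+e_0+e.$$

Let z = (1−1/H)y¹+z′/H. By (9),

$$\|\xi-u_I(z)\|_\infty\le2T/H+2(D+1)+M/2\le M-2N.$$

**Round again.** By Lemma 6 for u, there is a selection y², decodable from u(y²), with ‖ξ−u_I(y²)‖∞ ≤ M. The advice supplies u(y²)−ξ, which has norm at most M+T. The algorithm computes y².

Now modify x in three ways: use the central settings on the chosen groups, use y² on I, and switch groups to add π(ξ−u_I(y²)). The total change in features is

$$\delta+\bigl(f_I(y^2)-f_I(x)\bigr)+\bigl(\beta-f_I(y^2)\bigr)=0.$$

The result is therefore a solution. Extend y² arbitrarily to the reserve. It differs from this solution only in lost blocks and reserve blocks, of which there are at most W. Lemma 7 finds a solution. This step read O(N log W) = O(Φ log³Φ) bits.

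### Step 6: If x is shallow, guess a cap

For φ ∈ ℝ^D and h ≥ 0, define the *cap*

$$S(\varphi,h)=\{p\in S:\varphi\cdot p\le\min_{q\in S}\varphi\cdot q+h\}.$$

The next lemma shows that the direction of a large cap has a short description, whatever the dimension.

**Lemma 9.** Let 1 ≤ ρ < T be a power of two, let 0 ≤ h ≤ Tρ/4, and let κ be a positive integer. Put

$$\mathcal D=\{\varphi\in\mathbb Z^D\cap T\square:\ |S(\varphi,h)|\ge2^{-\kappa}|S|\}.$$

For each φ₀ ∈ 𝒟, some (κ+1)log(T/ρ) advice bits specify a φ ∈ 𝒟 with ‖φ−φ₀‖∞ ≤ ρ.

*Proof.* Suppose we know an integer vector c with ‖φ₀−c‖∞ ≤ R, where R ≥ 2ρ is a power of two. Initially c = 0 and R = T. Greedily compute a maximal subset 𝒩 of 𝒟∩(c+R□) whose points are pairwise more than R/2 apart in ℓ∞.

For φ ∈ 𝒩, consider the translated cap

$$S(\varphi,h)-\frac TR(\varphi-c)\ \subseteq\ (Q+T\square)\cap\Lambda.$$

These sets are disjoint. Otherwise there would be φ ≠ φ′ in 𝒩, and points p ∈ S(φ,h) and p′ ∈ S(φ′,h), with p−p′ = (T/R)(φ−φ′). This would give

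$$2h\ge\varphi\cdot(p-p')+\varphi'\cdot(p'-p)=\frac TR\|\varphi-\varphi'\|_2^2>\frac{TR}4\ge2h.$$

By (4), |𝒩| ≤ 2^{κ+1}. By maximality, some point of 𝒩 is within R/2 of φ₀. The advice names it, and we repeat with radius R/2. ∎

Define the *excess* of an option a ∈ Cᵢ by

$$\operatorname{ex}_\varphi(i,a)=\varphi\cdot v_i(a)-\min_{a'\in C_i}\varphi\cdot v_i(a').$$

Since x is shallow, a hyperplane separates some point of f_I(x)+G□ from Z. Normalize its normal φ* so that ‖φ*‖∞ = T. With the appropriate sign,

$$\sum_{i\in I}\operatorname{ex}_{\varphi^*}(i,x_i)\le G\|\varphi^*\|_1\le GDT.\tag{10}$$

Round φ* to a nearest integer vector φ₀. Then ‖φ₀‖∞ = T.

**Choose a scale.** For 1 ≤ j ≤ ℓ+1, put

$$\rho_j=T/G^j,\qquad \kappa_j=\log\frac{|S|}{|S(\varphi_0,2H\rho_j)|}.$$

We have 2Hρ₁ = 2T²/Φ, and the width of Q along φ₀ is at least 16DT‖φ₀‖₁. By (5), the first cap contains a fraction at most 1/(4Φ)+1/(8T) ≤ 1/2 of S. So κ₁ ≥ 1.

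On the other hand, κ_{ℓ+1} ≤ log|S| ≤ Φ² = 2^ℓ. Hence some j ≤ ℓ satisfies

$$\kappa_{j+1}\le2\kappa_j.$$

Put ρ = ρⱼ. The advice gives j and κ = ⌈κ_{j+1}⌉. Apply Lemma 9 with h = 2Hρ_{j+1} = 2Tρ/Φ. In total, O(κⱼ log²Φ) bits give a vector φ with

$$\|\varphi-\varphi_0\|_\infty\le\rho,\qquad\|\varphi-\varphi^*\|_\infty\le2\rho.$$

**Update the state.**

1. Freeze each reserve block at an option minimizing φ.
2. In each ordinary block, delete the options with φ-excess above 5Dρ.
3. Add the inequality φ·p ≤ min_{q∈S} φ·q + Hρ.

**Rules (R1) and (R2).** By (3), the φ-excess and the φ*-excess of an ordinary option differ by at most 4Dρ. If a block i ∈ I becomes lost, then xᵢ has φ*-excess above Dρ. By (10), the number of such blocks is at most

$$GT/\rho\le G^{\ell+1}\le T/\Phi^2.$$

This proves (R2). The shadow changes only in reserve blocks, newly lost blocks, and the at most T blocks that were already lost and active. This proves (R1).

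**Rule (R3).** Let y′ be the new shadow. For comparison, form y″ from the old shadow by using a φ*-minimizer in every block outside I. This changes at most Φ⁵T+T entries, so v(y″) lies in the old Q by (2).

By (10) and the diameter bound, every q in the old S satisfies

$$\varphi\cdot(v(y'')-q)\le GDT+2D\rho\,\Phi^3W.$$

The selection y′ minimizes φ in every reserve block. It differs from y″ in at most 2T ordinary blocks, and in each of them its φ-excess is at most 5Dρ. Hence φ·v(y′) ≤ φ·v(y″)+10DρT.

In the new state |φ| ≤ 5Dρ. Since G ≤ ρ and T ≤ W,

$$GDT+2D\rho\Phi^3W+10D\rho T+5D\rho W\le\Phi^5W\rho=H\rho.$$

Thus the new inequality has slack at least W|φ| at v(y′).

**Progress.** The new S lies in S(φ,Hρ). Since ‖φ−φ₀‖∞ ≤ ρ and DρΦ³W ≤ Hρ, this cap lies in S(φ₀,2Hρ). So |S| drops by a factor of at least 2^{κⱼ}, where κⱼ ≥ κ₁ ≥ 1. By Lemma 4(a), ν does not increase. The round has type B.

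### Time and bit size

Dissociation tests take 2^{O(N)}·poly time, and Lemma 5 takes N^{O(N)}·poly time. Listing S and 𝒟, and running Lemma 7, take W^{O(Φ)}·poly time. Everything else is linear programming and integer linear algebra. All these bounds are 2^{O(Φ log²Φ)}·poly.

To keep features short, write (8) in the ambient feature coordinates. Subtract an integer combination of the rows of π from w so that θ has entries in [0,1). This does not change ψ. The new coordinate then has absolute value at most 1+‖fᵢ(a)‖₁, with the norm taken in ambient coordinates. So each of the at most Φ carries multiplies the largest feature norm by O(1). The inequalities are defined by moves, points of S and integers of polynomial length, so they also have polynomial length.

This proves Proposition 8. ∎

## 5. From Selection to n-fold programs

We use the Steinitz lemma [19]: vectors of norm at most 1 in a d-dimensional normed space that sum to zero can be ordered so that all partial sums have norm at most d.

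### Proof of Theorem 1

The constraint **1**·xᵢ = qᵢ asks us to choose qᵢ columns of Aᵢ with repetition. This is Selection with qᵢ identical blocks. We reduce the multiplicities by the proximity argument of [8].

Use the norm ‖p‖ = maxⱼ|pⱼ|/Δⱼ. If the linear relaxation is feasible, take a vertex. It has at most 2r fractional entries. Round them up or down, preserving block sums, to obtain an integer vector y. Its error in the linking equations has norm at most 2r.

Let x be a solution closest to y in ℓ₁. Write x−y as a sign-compatible sum of k swaps, each raising one entry and lowering another in the same block. Their linking images d₁,…,d_k have norm at most 2, and their sum e has norm at most 2r. No nonempty subfamily sums to zero, since undoing it would give a closer solution.

Apply the Steinitz lemma to the vectors dⱼ−e/k, which have norm at most 4. In the resulting order, the partial sums of the dⱼ have norm at most 6r and are distinct. Hence

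$$k\le\prod_j(12r\Delta_j+1)\le4^\Phi.$$

We may therefore commit to max(0, y_a−4^Φ) copies of each column a. At most 4^Φ·nt choices remain, and we solve them as a Selection instance. ∎

### Proof of Theorem 2

For (b), shift the variables so that their lower bounds are zero. Dynamic programming over the pairs (Aᵢxᵢ,Bᵢxᵢ) lists the feasible linking images of each block in time (2UΔ)^{O(r+s)}·poly. Their entries are at most UΔ in absolute value. Now solve Selection.

For (a), we need a version of the brick decomposition of Cslovjecsek, Koutecký, Lassota, Pilipczuk and Polak [20]. We include a proof.

**Lemma 10.** There is F = 2^{(2sΔ)^{O(s)}} with the following property. Given B ∈ ℤ^{s×t} with entries bounded by Δ and b ∈ ℤ^s, in time F^{O(1)}·poly we can write b = Σ_{j=0}^s qⱼcⱼ, where qⱼ ∈ ℤ_{≥0}, cⱼ ∈ ℤ^s and ‖cⱼ‖∞ ≤ F. Moreover, every nonnegative integer solution of Bx = b is a sum consisting of qⱼ nonnegative integer solutions of Bx′ = cⱼ for each j.

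*Proof.* Merge equal columns. A decomposition of the merged vector can be distributed back to the original variables. So we may assume t ≤ (2Δ+1)^s.

Let E = (sΔ)^s, which bounds the subdeterminants of B. Consider all hyperplanes through 0 with integer normals of ℓ∞-norm at most E. Let 𝒞 be the set of points that have the same sign as b with respect to each normal. By Cramer's rule, a cone spanned by independent columns of B is defined by such normals. If it contains b, it therefore contains the closure of 𝒞.

That closure is a pointed cone. Its extreme rays have integer generators with entries at most (sE)^s, which we find by enumeration. Multiply the generators by E!. By Carathéodory's theorem, b = Σλⱼcⱼ for at most s of them, with all λⱼ > 0. Every strictly positive combination of these cⱼ lies in 𝒞.

Suppose λⱼ > t+1, and let x be a solution. By Carathéodory's theorem again, x ≥ x*/(t+1) for some vertex x* of {x ≥ 0 : Bx = b}. The columns in the support of x* are independent, and their cone contains every c_h. Write c_h = Bx^h with x^h ≥ 0 on this support. The factor E! makes x^h integral.

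Since x* = Σλ_h x^h, we have x ≥ x^j. We can subtract x^j from x and lower λⱼ by one, and the right-hand side stays in 𝒞.

We can thus split off qⱼ = max(0,⌈λⱼ⌉−t−1) pieces of each type. Let c₀ be the remaining right-hand side and put q₀ = 1. Its coefficients are at most t+1, which gives the bound F. ∎

Put U = (2F+4sΔ+1)^s. Consider a nonnegative integer solution of Bx = c with ‖c‖∞ ≤ F. By the Steinitz lemma, its columns, taken with multiplicity, can be ordered with all partial sums bounded by F+2sΔ. If there are more than U columns, two of the first U+1 partial sums coincide. We can then remove a solution of Bx′ = 0 with 0 < ‖x′‖₁ ≤ U. Repeating this writes x as one solution of ℓ₁-norm at most U plus kernel solutions of ℓ₁-norm at most U.

Define

$$O_i(c)=\{A_ix:\ x\in\mathbb Z_{\ge0}^t,\ B_ix=c,\ \|x\|_1\le U\}.$$

These sets can be listed by dynamic programming in time (2UΔ)^{O(r+s)}·poly. By the standard size bound for integer solutions, a feasible program (1) has a solution of ℓ₁-norm at most a computable q* = 2^{poly}.

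Apply Lemma 10 to each pair (Bᵢ,bᵢ). Replace block i by qⱼ choices from Oᵢ(cⱼ) for each j, and q* choices from Oᵢ(0), which contains 0. If a required set is empty, the program is infeasible. Otherwise we have an equivalent combinatorial n-fold program with entries at most UΔ. Since log U = (2sΔ)^{O(s)}, Theorem 1 proves (a). ∎

### Proof of Corollary 3

For (a), shift the lower bounds to zero. A variable with column a and range q becomes q choices from {0,a}. Apply Theorem 1. For Δ = 2^{r^δ} the exponent is Õ(r^{1+δ}), whereas the Strong ILP Hypothesis excludes O(r^{2+δ−ε}).

For (b), each position is a block. Its options are the mismatch vectors in {0,1}^k produced by the possible letters. If string j has radius dⱼ, add dⱼ choices from {0,eⱼ} as slack. The target is (d₁,…,d_k), and Φ = O(k log k). ∎
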